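# Quotients of rank zero of $J_0(Np^n)$

Claude

*Autonomous unpublished manuscript*

**Abstract.** It is conjectured that, as the level grows, half of the newforms of weight two and trivial character give rise to abelian varieties with finitely many rational points. Analytic methods reach a quarter. In this paper we obtain the conjectured proportion, as a lower bound, for the levels $Np^n$ with $p$ an odd prime and $n\to\infty$. If the $p$-parts of the Tate–Shafarevich groups are finite, we deduce that the rank of $J_0(Np^n)(\mathbf Q)$ is asymptotic to half the dimension of $J_0(Np^n)$.

## Introduction

Quotients of $J_0(N)$ with finite Mordell–Weil group have been a basic tool since Mazur's Eisenstein quotient [Maz] and Merel's winding quotient [Me]. Up to isogeny, $J_0(N)$ is a product of abelian varieties $A_f$ attached to newforms $f$. The expectation, which goes back to Brumer [Br] and Murty [Mu], is that almost every $A_f$ has the smallest rank allowed by its root number. Thus half of the $A_f$ should have rank zero, half should have rank one over the Hecke field, and the rank of $J_0(N)(\mathbf Q)$ should be asymptotic to $\frac12\dim J_0(N)$.

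By Kolyvagin and Logachev [KL], $A_f(\mathbf Q)$ is finite if $L(f,1)\ne0$. For the proportion of newforms with $L(f,1)\ne 0$,

- VanderKam [Va] and Kowalski and Michel [KM] obtained positive lower bounds at prime level,
- Iwaniec and Sarnak [IS] obtained $1/4$, and showed that any improvement, in a quantitative form, would exclude Landau–Siegel zeros,
- Iwaniec, Luo and Sarnak [ILS] obtained $9/32$ under the generalized Riemann hypothesis,
- Rouymi [Ro] and Balkanova and Frolenkov [BF] treated prime power levels, with proportions not exceeding $1/4$.

Here we study $A_f(\mathbf Q)$ by $p$-adic methods, and reach the conjectured constant.

**Theorem.** *Let $p$ be an odd prime and $N$ a positive integer prime to $p$. Among the newforms $f$ of weight two, trivial character and level $Np^n$, the proportion for which $A_f(\mathbf Q)$ is finite is at least*
$$\frac12-O(\eta^n),\qquad \eta=\Big(\frac{p+1}{2p}\Big)^{1/2}<1.$$

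The theorem is unconditional, and there is no hypothesis on the residual representations. We do not prove that $L(f,1)\neq0$ for these forms. We obtain the matching upper bound, and the rest of the conjecture for these levels, only under the assumption that the groups $\text{Ш}(A_f)[p^\infty]$ are finite (Theorem 6.2).

The argument runs as follows. Let $w(f)$ be the root number of $f$. Let $e(f)$ be the dimension of the strict Selmer group of the $p$-adic representation of $f$, which consists of the Selmer classes that vanish at $p$. View the newforms as points of the spectrum of the $p$-adic Hecke algebra of tame level $N$. We show that

(a) if $w(f)=(-1)^{e(f)}$, then $A_f(\mathbf Q)$ is finite,

(b) $e(f)$ is bounded, and upper semicontinuous for the Zariski topology,

(c) on every Zariski closed set the two values of $w(f)$ occur equally often, up to a small error.

By (b) and (c), the equality in (a) holds for half of the newforms. We never need to know the value of $e(f)$.

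Behind this lies the fact that the local condition at $p$ alternates with a sign while the global cohomology varies $p$-adically. This was found by Rubin [Ru] and Kobayashi [Ko] for twists of a supersingular elliptic curve, and by Burungale, Kobayashi, Nakamura and Ota [BKNO] for self-dual families of rank two. We do not need their signed submodules, because Nekovář's parity theorem [Ne] carries the information we require. The other input to (a) is the nonvanishing of $p$-adic logarithms of points, as in Burungale, Skinner and Wan [BSW]. Step (c) uses Harris's method of counting coinvariants [Ha], which Calegari and Emerton [CE] and Marshall [Mar] applied to automorphic forms.

Section 1 fixes notation and introduces the module of modular symbols. Statements (a) and (b) are proved in Sections 2 and 3. Section 4 contains the algebra needed for (c). In Section 5 we prove (c) and the main theorem (Theorem 5.2), and Section 6 draws consequences for $J_0(Np^n)$ and for Selmer groups.

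## 1. The setup

Fix an odd prime $p$, a positive integer $N$ prime to $p$, and embeddings of $\bar{\mathbf Q}$ into $\mathbf C$ and $\bar{\mathbf Q}_p$. Let $S$ consist of $\infty$ and the primes dividing $Np$, and let $G_S$ be the Galois group of the maximal extension of $\mathbf Q$ unramified outside $S$. Implied constants never depend on $n$.

By a *newform* we mean a normalized cuspidal newform of weight two and trivial character whose level divides $Np^n$ for some $n$. Let $\mathcal F_n$ be the set of those of level exactly $Np^n$, with Galois conjugate forms counted separately. The standard dimension formulas give $|\mathcal F_n|\asymp p^n$ for large $n$.

For a newform $f$ let $K_f\subset\bar{\mathbf Q}$ be its Hecke field. The abelian variety $A_f$ is simple over $\mathbf Q$, has dimension $[K_f:\mathbf Q]$, and satisfies $\mathrm{End}_{\mathbf Q}(A_f)\otimes\mathbf Q=K_f$. Put
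$$r(f)=\dim_{K_f}A_f(\mathbf Q)\otimes\mathbf Q,\qquad V_f=V_p(A_f)\otimes_{K_f\otimes\mathbf Q_p}\bar{\mathbf Q}_p .$$
Then $V_f$ is an irreducible two-dimensional representation of $G_S$, and $V_f\cong V_f^*(1)$. (See [Ri] for these facts.) The root number $w(f)$ is minus the eigenvalue of the Fricke involution on $f$.

Let $G=\mathrm{PGL}_2(\mathbf Q_p)$. For a compact open subgroup $U$ we write $\Lambda(U)=\mathbf Z_p[[U]]$, and a subscript $U$ denotes coinvariants. Let $U_0(p^n)\subset\mathrm{PGL}_2(\mathbf Z_p)$ be the subgroup of matrices that are upper triangular modulo $p^n$. It is normalized by
$$\omega_n=\begin{pmatrix}0&1\\p^n&0\end{pmatrix}.$$

For $L\mid N$ let $\Gamma_L\subset\mathrm{PGL}_2(\mathbf Q)$ be the image of the group of matrices in $\mathrm{GL}_2(\mathbf Z[1/p])$ that have positive determinant and are upper triangular modulo $L$. Let $D$ be the group of divisors of degree zero on $\mathbf P^1(\mathbf Q)$, and define
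$$M_L(U)=H_0\big(\Gamma_L,\ D\otimes\mathbf Z_p[G/U]\big).$$
By strong approximation, $\Gamma_L$ has finitely many orbits on $G/U$, and the stabilizers are congruence groups. So $M_L(U)$ is a finite sum of modules of weight two modular symbols. In particular it is finitely generated over $\mathbf Z_p$, and $M_L(U)\otimes\mathbf Q_p$ is the homology, relative to the cusps, of the modular curve for $\mathrm{PGL}_2$ with level $\Gamma_0(L)$ away from $p$ and level $U$ at $p$. For $U=U_0(p^n)$ there is one orbit, and the curve is $X_0(Lp^n)$.

Let $\mathbf T(U)$ be the $\mathbf Z_p$-algebra generated by the Hecke operators $T_\ell$, $\ell\notin S$, on $\bigoplus_{L\mid N}M_L(U)\otimes\mathbf Q_p$. These operators are semisimple. Each system of eigenvalues comes from a newform or an Eisenstein series, and so gives the Frobenius traces of a two-dimensional representation of $G_S$. Put
$$\mathbf T=\varprojlim_U\mathbf T(U),\qquad \mathbf M_L=\varprojlim_U M_L(U)/\text{torsion}.$$
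The module $\mathbf M_L$ carries commuting actions of $\mathbf T$, of $G$ (by right translation), and of the involution $\iota_L$ given by the diagonal action of $\left(\begin{smallmatrix}0&-1\\L&0\end{smallmatrix}\right)$, which normalizes $\Gamma_L$.

**Lemma 1.1.** (i) *For every $U$, the module $\mathbf M_L$ is finitely generated over $\Lambda(U)$, and $(\mathbf M_L)_U\otimes\mathbf Q_p=M_L(U)\otimes\mathbf Q_p$.*

(ii) *On $M_L(U_0(p^n))$ the Fricke involution of level $Lp^n$ is $\iota_L\omega_n$.*

*Proof.* If $U'$ is open and normal in $U$, then $M_L(U')_U=M_L(U)$. By compactness the $U$-coinvariants of $\varprojlim M_L(U')$ are therefore $M_L(U)$. This gives surjections
$$M_L(U)\to(\mathbf M_L)_U\to M_L(U)/\text{torsion},$$
and the second assertion of (i) follows. The first follows from Nakayama's lemma for an open pro-$p$ subgroup.

Let $W=\left(\begin{smallmatrix}0&-1\\Lp^n&0\end{smallmatrix}\right)$ and $U=U_0(p^n)$. Since $W$ differs from $\left(\begin{smallmatrix}0&-1\\L&0\end{smallmatrix}\right)$ by an element of $\Gamma_L$, the involution $\iota_L$ sends the class of $d\otimes U$ to that of $Wd\otimes WU$. We have $WU=\omega_nU$, so right translation by $\omega_n$ sends this to $Wd\otimes U$. This proves (ii). $\square$

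**Definition 1.2.** Each newform $f$ defines a homomorphism $x_f:\mathbf T\to\bar{\mathbf Q}_p$. A set of newforms is *closed* if it has the form $\{f: x_f(I)=0\}$ for an ideal $I$ of $\mathbf T$.

An intersection of closed sets is closed.

## 2. The strict Selmer group

Let $f$ be a newform. For every prime $\ell$ the torsion subgroup of $A_f(\mathbf Q_\ell)$ is finite, so $H^0(\mathbf Q_\ell,V_f)=0$. By local duality $H^2(\mathbf Q_\ell,V_f)=0$, and then $H^1(\mathbf Q_\ell,V_f)=0$ for $\ell\ne p$ by the Euler characteristic formula.

Let $H^1_{\rm f}(\mathbf Q_p,V_f)$ be the subspace of $H^1(\mathbf Q_p,V_f)$ spanned by the Kummer image of $A_f(\mathbf Q_p)$. The $p$-adic logarithm gives an isomorphism
$$H^1_{\rm f}(\mathbf Q_p,V_f)\cong\mathrm{Lie}(A_f)\otimes_{K_f}\bar{\mathbf Q}_p,\tag{1}$$
so this subspace is a line.

**Definition 2.1.** Let $\mathrm{Sel}(f)\subset H^1(G_S,V_f)$ be the space of classes whose localization at $p$ lies in $H^1_{\rm f}(\mathbf Q_p,V_f)$. The *strict Selmer group* $\mathrm{Sel}_0(f)$ is the space of classes whose localization at $p$ is zero. Put $e(f)=\dim\mathrm{Sel}_0(f)$.

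**Proposition 2.2.** (i) $e(f)=\dim H^2(G_S,V_f)$.

(ii) $e(f)\le\dim\mathrm{Sel}(f)\le e(f)+1$.

(iii) $r(f)\le\dim\mathrm{Sel}(f)$, *with equality if $\text{Ш}(A_f)[p^\infty]$ is finite.*

*Proof.* By the vanishing statements above, $\mathrm{Sel}_0(f)$ is the group of locally trivial classes in $H^1(G_S,V_f)$, and every class in $H^2(G_S,V_f)$ is locally trivial. So (i) is Poitou–Tate duality. Assertion (ii) follows from (1), and (iii) from the descent sequence for $A_f$. $\square$

We will use the following two theorems.

**Theorem 2.3** (Nekovář [Ne, Theorem B]). *For every newform $f$ we have $(-1)^{\dim\mathrm{Sel}(f)}=w(f)$.*

In weight two, Nekovář's theorem requires only that $p$ be odd.

**Theorem 2.4** (the $p$-adic analytic subgroup theorem, see [FP]). *Let $A$ be an abelian variety over $\bar{\mathbf Q}$, let $P\in A(\bar{\mathbf Q})$ have infinite order, and let $\mathfrak v$ be a $\bar{\mathbf Q}$-subspace of $\mathrm{Lie}(A)$. If the $p$-adic logarithm of $P$ lies in $\mathfrak v\otimes\bar{\mathbf Q}_p$, then $P$ lies in an algebraic subgroup of $A$ whose Lie algebra is contained in $\mathfrak v$.*

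We can now prove statement (a).

**Theorem 2.5.** *If $w(f)=(-1)^{e(f)}$, then $\mathrm{Sel}(f)=\mathrm{Sel}_0(f)$ and $A_f(\mathbf Q)$ is finite. Otherwise $\dim\mathrm{Sel}(f)=e(f)+1$.*

*Proof.* The assertions about $\mathrm{Sel}(f)$ follow from Proposition 2.2(ii) and Theorem 2.3.

Suppose that $\mathrm{Sel}(f)=\mathrm{Sel}_0(f)$ and that $P\in A_f(\mathbf Q)$ has infinite order. We apply Theorem 2.4, as is done in [BSW]. The class of $P$ in $\mathrm{Sel}(f)$ vanishes at $p$. By (1), the logarithm of $P$ lies in $\mathfrak v\otimes\bar{\mathbf Q}_p$, where $\mathfrak v$ is the hyperplane
$$\mathfrak v=\ker\big(\mathrm{Lie}(A_f)\otimes_{\mathbf Q}\bar{\mathbf Q}\to\mathrm{Lie}(A_f)\otimes_{K_f}\bar{\mathbf Q}\big).$$
Hence $P$ lies in a proper algebraic subgroup of $A_f$. But the identity component of the Zariski closure of $\mathbf ZP$ is a nonzero abelian subvariety defined over $\mathbf Q$, so it is all of $A_f$. This is a contradiction. $\square$

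## 3. The Hecke algebra

Statement (b) is the following theorem.

**Theorem 3.1.** *For every $k\ge0$ the set $\{f:e(f)\ge k\}$ is closed. It is empty for large $k$.*

Since the residual representations may be reducible, there need not be a two-dimensional representation of $G_S$ over $\mathbf T$. Two lemmas provide a substitute.

**Lemma 3.2.** *The ring $\mathbf T$ is reduced, has no $p$-torsion, and is a finite product of complete Noetherian local rings with finite residue fields. There is a continuous two-dimensional pseudocharacter $t:G_S\to\mathbf T$ with $x_f\circ t=\mathrm{tr}\,V_f$ for every $f$.*

*Proof.* Each $\mathbf T(U)$ is reduced, and finite and free over $\mathbf Z_p$. The traces of the representations attached to its systems of eigenvalues send $\mathrm{Frob}_\ell$ to $T_\ell$. By the Chebotarev theorem they define a pseudocharacter with values in $\mathbf T(U)$, and $t$ is the limit of these.

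The profinite ring $\mathbf T$ is a product of local rings, and it acts faithfully on $\mathbf M=\bigoplus_L\mathbf M_L$. Let $U$ be pro-$p$. By Nakayama's lemma each local factor contributes a nonzero summand to the finite group $\mathbf M_U/p\mathbf M_U$, so there are finitely many factors. Each is topologically generated by the values of $t$, and is therefore a quotient of the universal deformation ring of a residual pseudocharacter of $G_S$. These rings are Noetherian [Ch, §3]. $\square$

**Lemma 3.3.** *There is a finitely generated $\mathbf T$-module $R$, with a continuous $\mathbf T$-linear action of $G_S$, such that $R\otimes_{\mathbf T,x_f}\bar{\mathbf Q}_p\cong V_f\oplus V_f$ for every newform $f$.*

*Proof.* We use the Cayley–Hamilton algebra of $t$ (compare [Ch]). Let $R$ be the quotient of $\mathbf T[G_S]$ by the ideal $\{a:t(ab)=0\text{ for all }b\}$, with $G_S$ acting by left multiplication.

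Modulo each minimal prime of $\mathbf T$, the pseudocharacter $t$ is the trace of a two-dimensional representation over a field, so the form $t(ab)$ has rank at most four. Since $\mathbf T$ is reduced and Noetherian, there are therefore $g_1,\dots,g_s\in G_S$ such that $a\mapsto(t(ag_i))_i$ embeds $R$ in $\mathbf T^s$. Thus $R$ is finitely generated and the action is continuous.

The identity
$$ab+ba-t(a)b-t(b)a+t(a)t(b)-t(ab)=0\tag{2}$$
holds for $2\times2$ matrices. Hence it holds in $R$, and in $R_f=R\otimes_{x_f}\bar{\mathbf Q}_p$. As $V_f$ is irreducible, it defines a trace-preserving surjection $R_f\to\mathrm{End}(V_f)$. It remains to show that this map is injective.

Let $j$ lie in the kernel. By (2), $j$ anticommutes with every element of trace zero. Choose $a,b\in R_f$ mapping to $\left(\begin{smallmatrix}1&0\\0&-1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$. Then $j$ anticommutes with $a$, $b$ and $ab$, so $abj=jab=-abj$. But (2) gives $(ab)^2=-1$, so $j=0$. $\square$

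*Proof of Theorem 3.1.* Let $Y=H^2(G_S,R)$. The group $G_S$ has $p$-cohomological dimension at most two, and its cohomology with coefficients in a finite $p$-group is finite [NSW, §8.3]. So $H^2(G_S,\cdot)$ is right exact on finitely generated $\mathbf T$-modules with continuous action. In particular
$$Y/IY=H^2(G_S,R/IR)$$
for every ideal $I$. Taking for $I$ the Jacobson radical shows that the compact module $Y$ is finitely generated. Taking $I=\ker x_f$, and using Lemma 3.3 and Proposition 2.2(i), we get
$$\dim\ Y\otimes_{x_f}\bar{\mathbf Q}_p=2e(f).$$
Therefore $e(f)$ is bounded, and $e(f)\ge k$ if and only if $x_f$ kills the Fitting ideal $\mathrm{Fitt}_{2k-1}(Y)$. $\square$

## 4. Coinvariants of Iwasawa modules

Call a $\mathbf Z_p[G]$-module $X$ *coadmissible* if the action of each compact open subgroup $U$ extends, compatibly as $U$ varies, to make $X$ a finitely generated $\Lambda(U)$-module. For any finitely generated $\Lambda(U)$-module $X$ write
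$$d(X,U)=\dim X_U\otimes\mathbf Q_p .$$

**Theorem 4.1.** *If $X$ is coadmissible, then there is a rational number $c$ such that*
$$d(X,U_0(p^n))=cp^n+O(\eta^np^n),\qquad \mathrm{tr}\big(\omega_n\mid X_{U_0(p^n)}\otimes\mathbf Q_p\big)=O(\eta^np^n).$$

We first treat torsion modules, and then compare a general module with a free one.

Let $K_m\subset\mathrm{PGL}_2(\mathbf Z_p)$ be the principal congruence subgroup of level $p^m$, and let $A_m$ be its diagonal subgroup. The group $K_2$ is uniform, so $\Lambda(K_2)$ is a Noetherian domain. The *rank* of a module will mean its rank over $\Lambda(K_2)$.

**Lemma 4.2.** *If $C$ is a finitely generated $\Lambda(K_2)$-module of rank zero, then $d(C,A_2K_m)=O(\eta^{2m}p^{2m})$.*

*Proof.* This is Marshall's inclusion–exclusion argument [Mar, §3], in a form that gives a saving for every odd $p$.

Write $\Lambda=\Lambda(K_2)$. The module $C$ is a quotient of a finite sum of modules $\Lambda/\Lambda\lambda$ with $\lambda\ne0$, so we may assume that $C=\Lambda/\Lambda\lambda$. Dividing $\lambda$ by a power of $p$ does not change $d(C,\cdot)$, so we may also assume that $\lambda\notin p\Lambda$. Let $W$ be the Pontryagin dual of $C/pC$, and for $2\le l\le m$ put
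$$a(l,m)=\dim_{\mathbf F_p}W^{A_lK_m}.$$
Then $d(C,A_2K_m)\le a(2,m)$.

The graded ring of $\Lambda/p\Lambda$ is $\mathbf F_p[X_1,X_2,X_3]$ by [DDMS, Theorem 7.24]. The graded module of $(C/pC)_{K_m}$ is a quotient of this ring by an ideal containing the symbol of $\lambda$ and the elements $X_i^{p^{m-2}}$. Counting the monomials not divisible by the leading monomial of that symbol gives Harris's bound: there is a constant $c_0$ with
$$a(l,m)\le\dim W^{K_m}\le c_0\,p^{2m}.\tag{3}$$

Now suppose that $m-l\ge3$, and put
$$h=\begin{pmatrix}1+p^l&0\\0&1\end{pmatrix},\quad u=\begin{pmatrix}1&p^{m-l-1}\\0&1\end{pmatrix},\quad z=\begin{pmatrix}1&-p^{m-1}\\0&1\end{pmatrix}.$$
Then $u\in K_2$ and $uhu^{-1}=zh$. The image of $z$ in $K_2/K_m$ is central of order $p$, and is not a power of $h$.

Let $B=A_lK_m$ and $B'=uBu^{-1}$. Modulo $K_m$ these groups are generated by $h$ and $zh$ respectively. Hence $B\cap B'=A_{l+1}K_m$, and $BB'$ is a normal subgroup of index $p$ in $A_lK_{m-1}$.

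A representation of $\mathbf Z/p\mathbf Z$ over $\mathbf F_p$ has dimension at most $p$ times that of its invariants. So $W^B\cap W^{B'}=W^{BB'}$ has dimension at most $p\,a(l,m-1)$. Also $W^B+W^{B'}\subset W^{B\cap B'}$. Therefore
$$2a(l,m)\le a(l+1,m)+p\,a(l,m-1).$$
Since $\eta^2=\frac12+\frac1{2p}$, induction on $m-l$ gives
$$a(l,m)\le c_0\,\eta^{2(m-l-2)}p^{2m},$$
the cases $m-l\le2$ being covered by (3). Taking $l=2$ proves the lemma. $\square$

**Lemma 4.3.** *Let $H\supset K_2$ be a compact open subgroup of $G$, and let $X$ be a finitely generated $\Lambda(H)$-module of rank $\rho$. There is a finitely generated $\Lambda(H)$-module $C$ of rank zero such that, for every open subgroup $U\subset H$,*
$$\Big|\,d(X,U)-\rho\,\frac{[H:U]}{[H:K_2]}\,\Big|\le d(C,U).$$

*Proof.* A finite normal subgroup of $H$ is centralized by an open subgroup of $G$, and is therefore trivial. By [AB, Theorem A], the algebra $\mathbf F_p[[H]]$ of a compact $p$-adic Lie group with no nontrivial finite normal subgroup is a prime ring. It follows that the Noetherian ring $\Lambda(H)$ is prime. By Goldie's theorem it has a simple Artinian ring of fractions $Q$.

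Thus $Q\otimes X^a\cong Q^b$ for some integers $a\ge1$ and $b\ge0$. Clearing denominators gives homomorphisms
$$\Lambda(H)^b\to X^a,\qquad X^a\to\Lambda(H)^b$$
whose cokernels $C_1$ and $C_2$ satisfy $Q\otimes C_i=0$. Every element of $C_i$ is killed by a non-zero-divisor, so $C_i$ has rank zero. In particular $a\rho=b[H:K_2]$. Since taking coinvariants is right exact,
$$|a\,d(X,U)-b[H:U]|\le d(C_1\oplus C_2,U).$$
So we may take $C=C_1\oplus C_2$. $\square$

*Proof of Theorem 4.1.* Write $n=2m+i$ with $i\in\{0,1\}$ and $m\ge1$, and treat each value of $i$ separately. Conjugation by $\mathrm{diag}(p^m,1)$ takes $\omega_n$ to $\omega_i$, and takes $U_0(p^n)$ to
$$H_m=\Big\{\begin{pmatrix}\alpha&\beta\\\gamma&\delta\end{pmatrix}:\ \alpha,\delta\in\mathbf Z_p^\times,\ \beta\in p^m\mathbf Z_p,\ \gamma\in p^{m+i}\mathbf Z_p\Big\}\Big/\mathbf Z_p^\times .$$
Let $H_m'=H_m\langle\omega_i\rangle$, which contains $H_m$ with index two. All these groups lie in the fixed compact group $H=H_1'$, which contains $K_2$. Moreover $H_m\supset A_2K_{m+1}$.

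Let $\rho$ be the rank of $X$, and let $\mu$ be the Haar measure on $G$ with $\mu(K_2)=1$. Lemmas 4.2 and 4.3 give
$$d(X,H_m)=\frac{\rho}{\mu(H_m)}+O(\eta^np^n),\qquad d(X,H_m')=\frac{\rho}{2\mu(H_m)}+O(\eta^np^n).$$
Here $\mu(H_m)=\mu(U_0(p^n))=p^{1-n}\mu(U_0(p))$, which proves the first assertion. The trace in the second assertion equals $2d(X,H_m')-d(X,H_m)$. $\square$

## 5. Root numbers, closed sets, and the main theorem

The next theorem is statement (c).

**Theorem 5.1.** *If $Z$ is a closed set of newforms, then there is a rational number $c_Z$ such that*
$$|Z\cap\mathcal F_n|=c_Zp^n+O(\eta^np^n),\qquad\sum_{f\in Z\cap\mathcal F_n}w(f)=O(\eta^np^n).$$

*Proof.* Let $Z$ be defined by the ideal $I$. For a level $q=Lp^n$ with $L\mid N$, let $S_Z(q)\subset S_2(\Gamma_0(q))$ be the span of the forms $f(kz)$ with $f\in Z$. Let $s(q)$ be its dimension and $\tau(q)$ the trace of the Fricke involution on it.

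Put $X=\mathbf M_L/I\mathbf M_L$. By Lemma 1.1(i) and the semisimplicity of the Hecke operators, $X_{U_0(p^n)}\otimes\bar{\mathbf Q}_p$ is the sum of the eigenspaces killed by $I$ in the modular symbols of level $q$. As a module for the Fricke involution, it therefore consists of two copies of $S_Z(q)$ and an Eisenstein part. The dimension of the latter is less than the number of cusps, which is $O(p^{n/2})=O(\eta^np^n)$.

Since $p$ is odd, $X$ is the direct sum of the two eigenspaces of $\iota_L$, and both are coadmissible. Applying Theorem 4.1 to each of them, and using Lemma 1.1(ii), we obtain
$$s(Lp^n)=c_Lp^n+O(\eta^np^n),\qquad\tau(Lp^n)=O(\eta^np^n)\tag{4}$$
with $c_L\in\mathbf Q$.

It remains to remove the oldforms. Let $f\in Z$ have level $q_f$ dividing $q$. It contributes to $S_Z(q)$ the lines spanned by the forms $f(kz)$ with $k\mid q/q_f$. The Fricke involution exchanges the lines indexed by $k$ and $q/(q_fk)$, and acts on a fixed line by $-w(f)$. Thus $f$ contributes $-w(f)$ to $\tau(q)$ if $q/q_f$ is a square, and $0$ otherwise.

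By Möbius inversion, with $\mu$ now the Möbius function and $q=Np^n$,
$$|Z\cap\mathcal F_n|=\sum_{k\mid q}(\mu*\mu)(k)\,s(q/k),\qquad\sum_{f\in Z\cap\mathcal F_n}w(f)=-\sum_{k^2\mid q}\mu(k)\,\tau(q/k^2).$$
Only divisors $k$ of $Np^2$ contribute, so the theorem follows from (4). $\square$

The theorem of the introduction is the case of the next result in which $Z$ is the set of all newforms.

**Theorem 5.2.** *For every closed set $Z$ of newforms,*
$$\#\{f\in Z\cap\mathcal F_n:\ A_f(\mathbf Q)\text{ is finite}\}\ \ge\ \tfrac12|Z\cap\mathcal F_n|-O(\eta^np^n).$$

*Proof.* By Theorem 3.1 the sets $Z_k=\{f\in Z:e(f)\ge k\}$ are closed, and only finitely many are nonempty. Applying Theorem 5.1 to $Z_k$ and $Z_{k+1}$ and subtracting, we find that
$$\sum_{f\in Z\cap\mathcal F_n,\ e(f)=k}w(f)=O(\eta^np^n).\tag{5}$$
Multiply by $(-1)^k$ and sum over $k$. This gives
$$\#\{f\in Z\cap\mathcal F_n:\ w(f)=(-1)^{e(f)}\}=\tfrac12|Z\cap\mathcal F_n|+O(\eta^np^n).\tag{6}$$
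By Theorem 2.5, $A_f(\mathbf Q)$ is finite for every form counted in (6). $\square$

**Remark 5.3.** The newforms belonging to a given maximal ideal of $\mathbf T$ form a closed set, because $\mathbf T$ is a product of local rings. So Theorem 5.2 also applies within each congruence class modulo $p$.

## 6. Applications

We keep the assumptions that $p$ is odd and does not divide $N$.

**Theorem 6.1.** *The Jacobian $J_0(Np^n)$ has a quotient over $\mathbf Q$ with finite Mordell–Weil group and dimension at least $\big(\frac12-O(\eta^n)\big)\dim J_0(Np^n)$.*

*Proof.* Up to isogeny, $J_0(Np^n)$ is a product of the $A_f$, with $f$ running over the Galois orbits of newforms of level $Lp^j$ for $L\mid N$ and $j\le n$. The multiplicity of $A_f$ is $n-j+1$ times the number of divisors of $N/L$, and $\dim A_f$ is the size of the orbit of $f$.

Apply Theorem 5.2 with each $L$ in place of $N$. Since $\eta p>1$, the total error is
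$$O\Big(\sum_{j\le n}(n-j+1)\eta^jp^j\Big)=O(\eta^np^n).\qquad\square$$

Let $\sigma_n$ be the proportion of $f\in\mathcal F_n$ for which $\text{Ш}(A_f)[p^\infty]$ is infinite. Conjecturally $\sigma_n=0$.

**Theorem 6.2.** (i) *Outside a proportion $O(\sigma_n+\eta^n)$ of $\mathcal F_n$, we have $r(f)=0$ when $w(f)=1$, and $r(f)=1$ when $w(f)=-1$.*

(ii) *If $\text{Ш}(J_0(Np^n))[p^\infty]$ is finite for every $n$, then*
$$\mathrm{rank}\,J_0(Np^n)(\mathbf Q)=\big(\tfrac12+O(\eta^n)\big)\dim J_0(Np^n).$$

*Proof.* Suppose that $e(f)\ge1$ and $w(f)=(-1)^{e(f)}$. Then $r(f)=0$ by Theorem 2.5, while $\mathrm{Sel}(f)\ne0$. So $\text{Ш}(A_f)[p^\infty]$ is infinite by Proposition 2.2(iii). Applying (6) to the closed set $\{f:e(f)\ge1\}$ therefore gives
$$\#\{f\in\mathcal F_n:e(f)\ge1\}\le\big(2\sigma_n+O(\eta^n)\big)|\mathcal F_n|.\tag{7}$$
If $e(f)=0$, then Theorem 2.5 shows that $\dim\mathrm{Sel}(f)=(1-w(f))/2$. This equals $r(f)$ whenever $\text{Ш}(A_f)[p^\infty]$ is finite, and (i) follows.

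Under the hypothesis of (ii), $\text{Ш}(A_f)[p^\infty]$ is finite for every newform $f$. The ranks $r(f)$ are bounded, by Proposition 2.2 and Theorem 3.1. So (i) and Theorem 5.1 give
$$\sum_{f\in\mathcal F_n}r(f)=\tfrac12|\mathcal F_n|+O(\eta^np^n),$$
and likewise with each divisor of $N$ in place of $N$. The rank of $A_f(\mathbf Q)$ is the sum of $r$ over the Galois orbit of $f$. Summing over the levels as in the proof of Theorem 6.1 proves (ii). $\square$

Without any assumption on Tate–Shafarevich groups, the Selmer ranks still have a limiting distribution.

**Theorem 6.3.** *There are nonnegative rational numbers $\delta_0,\delta_1,\dots$, almost all zero and with sum $1$, such that the proportion of $f\in\mathcal F_n$ with $\dim\mathrm{Sel}(f)=k$ is*
$$\tfrac12(\delta_k+\delta_{k-1})+O(\eta^n),$$
*where $\delta_{-1}=0$. Moreover $\liminf_n\sigma_n\ge\frac12(1-\delta_0)$.*

*Proof.* By Theorems 3.1 and 5.1, the proportion of $f\in\mathcal F_n$ with $e(f)=k$ is $\delta_k+O(\eta^n)$ for a rational number $\delta_k$, which vanishes for large $k$. By (5) and Theorem 2.5, up to the same error, half of these forms have Selmer rank $k$ and half have Selmer rank $k+1$. The last assertion follows from (7). $\square$
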